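# Dynamic Set Cover in $O(f)$ Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In fully dynamic set cover each element lies in at most $f$ sets, so reading an insertion takes $\Theta(f)$ time. We achieve this update time for both classical approximation ratios, on weighted instances.

- We maintain a $(1+\varepsilon)f$-approximation deterministically in $O(f/\varepsilon)$ worst-case time. In particular, a $(2+\varepsilon)$-approximate vertex cover can be maintained in constant worst-case time.
- For $f\le \mathrm{poly}(n)$, we maintain a cover of expected ratio $(1+\varepsilon)H_n$ in $O(f/\varepsilon^2)$ expected amortized time against an oblivious adversary. No $o(f\log n)$ bound was known for logarithmic approximation.

## 1. Introduction

We are given $m$ sets with costs $c_S\in[1,C]$. Elements are inserted and deleted, starting from an empty universe. An inserted element comes with the list of the at most $f$ sets containing it. At any time at most $n$ elements are live, and each set contains at most $\Delta\le n$ of them. We must maintain a cover of the live elements whose cost is close to the current optimum $\mathrm{OPT}$. The *recourse* is the number of changes to the cover per update.

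The static ratios are $f$ and $H_\Delta=\sum_{i\le\Delta}1/i\le 1+\ln n$. Both are essentially optimal under standard assumptions [DS14, KR08]. The best previous dynamic bounds and ours are listed below. All are deterministic unless marked.

| Ratio | Update time | Type | Source |
|---|---|---|---|
| $(1+\varepsilon)f$ | $O_\varepsilon(f\log f+f\log C)$ | amortized | [BSZ25] |
| $(1+\varepsilon)f$ | $O_\varepsilon(f\log^* f+f\log C)$ | amortized, randomized | [BSZ25] |
| $(1+\varepsilon)f$ | $O(f\log n/\varepsilon^2)$ | worst case | [SUZ24] |
| $(1+\varepsilon)f$ | $O(f/\varepsilon)$ | worst case | **Theorem 1** |
| $O(\log n)$ | $O(f\log n)$ | amortized | [GKKP17] |
| $(1+\varepsilon)\ln n$ | $O(f\log n/\varepsilon^5)$ | amortized | [SU23] |
| $(1+\varepsilon)\ln n$ | $O(f\log n/\varepsilon^2)$ | worst case | [SUZ24] |
| $(1+\varepsilon)H_n$ in expectation | $O(f/\varepsilon^2)$ for $f\le\mathrm{poly}(n)$ | amortized, randomized | **Theorem 2** |

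Bukov, Solomon and Zhang [BSZ25, Question 1.1] ask whether a ratio approaching $f$ or $\ln n$ is possible with update time approaching $O(f)$. Solomon, Uzrad and Zhang [SUZ24] ask whether $O_\varepsilon(f\log n)$ can be improved at all for the greedy ratio, even with amortization. Paul and Solomon [PS26] recently combined that time with ratio $O(\log n)$ and constant worst-case recourse. They note that it remains the best known time even with unrestricted recourse.

For $(2+\varepsilon)$-approximate vertex cover, $O(1/\varepsilon^2)$ amortized time was known [BK19]. The worst-case bound was $O_\varepsilon(\log^3 n)$ in [BHN17] and $O(\log n/\varepsilon^2)$ in [SUZ24].

Our algorithms assign each live element to a set of the cover that contains it. A *reassignment* is a change of that set.

**Theorem 1.** A $(1+\varepsilon)f$-approximate weighted set cover can be maintained deterministically in $O(f/\varepsilon)$ worst-case time per update. A variant has $O(f/\varepsilon)$ amortized time and $O(1/\varepsilon)$ amortized recourse and reassignments.

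**Theorem 2.** Let $\lambda=\log(2f\Delta)/\log(2\Delta)$. There is a randomized algorithm that always maintains a feasible cover and has the following guarantees on every fixed update sequence.

- After each update, the expected cost is at most $(1+\varepsilon)H_\Delta\cdot\mathrm{OPT}$.
- The expected amortized update time is $O(\lambda f/\varepsilon^2)$.
- The expected amortized recourse and number of reassignments are $O(\lambda/\varepsilon^2)$.

Taking $\Delta=n$ gives $\lambda=O(1)$ whenever $f\le\mathrm{poly}(n)$.

Weighted dominating set in graphs of maximum degree $d$ is the case $f=\Delta=d+1$. An edge update deletes and reinserts its two endpoints [SUZ24]. We therefore get expected ratio $(1+\varepsilon)H_{d+1}$ in $O(d/\varepsilon^2)$ expected amortized time, counting the initial vertex insertions as updates. The previous bound was $O(d\log n/\varepsilon^2)$.

The earlier greedy algorithms are deterministic, and ours is not. Its bound on reassignments is impossible without randomization.

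**Theorem 3.** For every constant $c$, any deterministic algorithm that maintains a $(c\log n)$-approximate cover and an assignment can be forced to make $\Omega(n\log n)$ reassignments in $n$ insertions, with unit costs and $f=O(n\log n)$.

Theorem 3 constrains algorithms that spend $\Theta(f)$ time per reassignment. It is not a general time lower bound, and a deterministic or worst-case version of the time bound in Theorem 2 remains open.

**Techniques.** Levels, dirt counters and partial rebuilds come from [AAGPS19, BHN19, SU23]. In those schemes an inserted element may be processed once per level. We avoid this with three new ideas.

1. For Theorem 1, a new element reserves dual capacity against *truncated* loads. A single rebuild then settles it permanently.
2. Background rebuilding, as in [SUZ24], is scheduled on a stack so that only one rebuild runs at a time.
3. For Theorem 2, each level learns which sets keep receiving new elements and uses them to stop later elements early. The learning state of a level never depends on that level's own random choices.

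The learning uses multiplicative weights and randomized rounding, as in online set cover [AAABN09]. The summation of stopping probabilities in Lemma 9 resembles an argument in [GLMRT10].

**Model.** We use a word RAM with word size $w=\Omega(\log(nmC/\varepsilon))$ and integer costs. The bounds $n,f,\Delta$ are known, and live elements have distinct identifiers in $[n]$. Memory is initially zero, which lazy initialization simulates with constant overhead. Preprocessing takes $O(m)+\mathrm{poly}(w)$ time and space is polynomial.

The cover can be listed in constant time per set. Its cost, membership in it, and the assignment can be queried in constant time. As in [SUZ24], the worst-case algorithm may switch to a cover prepared in the background, so we claim no worst-case recourse bound.

Logarithms are base 2. We take $\varepsilon\le 2^{-7}$ to be a power of two and prove ratios with $1+O(\varepsilon)$ in place of $1+\varepsilon$. Sums over elements range over live elements.

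## 2. Levels, dirt and rebuilds

Each set in the cover has an integer level. To *buy $S$ at level $l$* is to put it in the cover at level $l$, unless it is already there at a level $\le l$.

Each live element $e$ has a level $\ell(e)$ and a *price* $y_e\in[2^{\ell(e)-1},2^{\ell(e)}]$. It is assigned to a set that was bought at level $\ell(e)$. Each level $l$ holds an amount $d_l\ge0$ of *dirt*. Write

$$U_l=\{e:\ell(e)\ge l\},\quad u_l=|U_l|,\quad D_l=\sum_{j\ge l}d_j,\quad Y=\sum_e y_e,\quad W=\sum_l2^ld_l .$$

Since $\sum_l2^lu_l=2\sum_e2^{\ell(e)}\le4Y$,

$$d_l\le\kappa u_l\text{ for all }l\quad\Longrightarrow\quad W\le4\kappa Y.\tag{1}$$

A *rebuild at $r$* removes all sets of level $\ge r$ and sets $d_l=0$ for all $l\ge r$. It then gives the elements of $U_r$ new sets, new prices, and new levels $\ge r$. We say that it *resets* every level $\ge r$. It keeps the cover feasible and does not change $U_l$ for $l\le r$.

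Let $\Gamma=\{2^i(1+j\varepsilon):i,j\in\mathbb Z,\ 0\le j<1/\varepsilon\}$. Consecutive points of $\Gamma$ have ratio at most $1+\varepsilon$, and rounding down to $\Gamma$ takes constant time.

Rebuilds use a bucket queue with keys in $\Gamma\cap[2^{-O(w)},2^{O(w)}]$. A bit vector of $O(1/\varepsilon)$ words marks the nonempty buckets. If no key falls below the last extracted minimum, then $k$ operations take $O(k+1/\varepsilon)$ time.

## 3. A primal–dual structure with truncated loads

Define the truncated load of a set and its threshold level by

$$\Lambda_S(t)=\sum_{e\in S}\min(y_e,t),\qquad k(S)=\min\{k\in\mathbb Z:\Lambda_S(2^k)+2^k>c_S\}.$$

**Insert $e$.** Before adding $e$, choose $S\ni e$ minimizing $k(S)$, and let $l=k(S)$. Buy $S$ at level $l$ and assign $e$ to it. Set $\ell(e)=l$ and $y_e=2^{l-1}$, and add 1 to $d_l$. The element is *fresh* until it takes part in a rebuild, and *settled* from then on.

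**Delete $e$.** Remove $e$. For each $S\ni e$ in the cover, add $1/f$ to the dirt of the level of $S$.

**Rebuild at $r$.** Let $t=2^{r-1}$, and make all elements of $U_r$ *active* with price $t$. While an active element remains, let $t^+$ be the successor of $t$ in $\Gamma$ and do one of the following.

- Suppose some set $S$ with an active element would have total price above $c_S$ if all active prices were $t^+$. Buy $S$ at the level $l$ with $2^{l-1}\le t<2^l$. Assign its active elements to it at level $l$, and make them inactive.
- If there is no such set, raise $t$ and all active prices to $t^+$.

All levels lie between $-\lceil\log n\rceil$ and $\lfloor\log C\rfloor+2$, and the last of these is always empty. We rebuild only at levels in this range.

Fresh elements may overload a set. The next lemma shows that the truncation at the start of a rebuild makes room for every element that the rebuild settles.

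**Lemma 1.** The settled elements of any set $S$ have total price at most $c_S$.

*Proof.* We show by induction that, for every integer $j$,

$$\sum_{e\in S:\ e\text{ settled or }\ell(e)\ge j}\min(y_e,2^{j-1})\le c_S.\tag{2}$$

Taking $j$ large gives the lemma. Deletions preserve (2).

An insertion into $S$ at level $l$ affects only $j\le l$. For such $j$ we have $j-1<k(S)$ before the insertion. The new left side is at most the old value of $\Lambda_S(2^{j-1})+2^{j-1}$, which is at most $c_S$.

Consider a rebuild at $r$. For $j\le r$, each element of $U_r\cap S$ contributes $2^{j-1}$ both before and after.

For $j>r$, no fresh element has level $\ge j$ afterwards, so it suffices to bound the total settled price in $S$. Just after the prices in $U_r$ are set to $2^{r-1}$, this total equals the old left side of (2) for $j=r$. It is therefore at most $c_S$. Afterwards, prices in $S$ rise only if the total price of all its elements stays at most $c_S$. ∎

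**Lemma 2.** The cover costs at most $(1+\varepsilon)f(Y+W)$, and $Y\le\mathrm{OPT}+W$.

*Proof.* Summing Lemma 1 over an optimal cover shows that the settled prices total at most $\mathrm{OPT}$. The unit of dirt created by a fresh element $e$ is still present and contributes $2^{\ell(e)}\ge y_e$ to $W$. This proves the second claim.

Let $S$ be in the cover at level $l$, and consider the purchase that gave it this level. At that moment, $c_S<\Lambda_S(2^l)+2^l$ if an insertion made the purchase, and that insertion left a unit of dirt at level $l$. If a rebuild made it, then $c_S<(1+\varepsilon)\Lambda_S(2^l)$.

Level $l$ has not been reset since. A rebuild at $r>l$ changes only prices that are, and remain, at least $2^l$. Hence $\Lambda_S(2^l)$ has decreased only through deletions. Each deletion decreased it by at most $2^l$ and left $1/f$ dirt at level $l$ on account of $S$.

Thus $c_S\le(1+\varepsilon)\big(\sum_{e\in S}y_e+fW_S\big)$, where $W_S$ is the contribution to $W$ of the dirt just attributed to $S$. Sum over $S$. ∎

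Let $r(N)$ be the least level in the range with $u_r\le N$.

**Lemma 3.** In the worst case, an update takes $O(f)$ time and a rebuild at $r$ takes $O(fu_r+fD_r+1/\varepsilon)$ time. The values $r(N)$ and $D_r$ can be found in $O(1)$ time.

*Proof.* **Thresholds.** For each set and level, store the number and total price of the set's elements at that level. Also store the set's total price, $k(S)$, the total price at levels $\le k(S)$, and the number of elements at levels $>k(S)$. These give $\Lambda_S(2^k)$ in constant time for $k=k(S)\pm O(1)$.

Let $g(t)=\Lambda_S(t)+t$, and let $g'$ be the same function with one more element. Then $g(t)\le g'(t)\le g(t)+t\le g(2t)$. So adding or removing an element changes $k(S)$ by at most one, and takes $O(1)$ time per incident set.

**Queries.** Pătraşcu and Demaine [PD06] maintain an array of $L$ positive integers under $\delta$-bit additive updates, prefix-sum queries, and searches for a given prefix sum. Their structure is deterministic and takes $O(1+\log L/\log(w/\delta))$ worst-case time per operation. This is constant for $L=O(w)$ and $\delta=O(\log w)$.

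Apply it to the per-level element counts and to the integers $fd_l$, using unit changes. A counter $x$ is stored as $(L+1)x+1$ to keep it positive.

**Rebuilds.** Keep per-level lists of elements and of cover sets, and a bit mask of the levels holding anything. Each cover set of level $\ge r$ was bought for an element of its own. That element is still in $U_r$ or has left $1/f$ dirt at the set's level. So clearing the levels $\ge r$ takes $O(1+u_r+fD_r)$ time.

Build the incidence lists of $U_r$. Suppose $S$ has $a_S>0$ active elements and its other elements have total price $P_S$. Give it the key $\max\{t,(c_S-P_S)/a_S\}$, rounded down to $\Gamma$. It may be bought exactly when its key equals $t$.

We repeatedly extract a set of minimum key, advance $t$ to that key, and buy the set. Deactivating an element changes at most $f$ keys. Finally, we remove and re-add each element of $U_r$ in the tables above. ∎

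## 4. Proof of Theorem 1

### 4.1 The schedule

Let $s=1/\varepsilon$ and $J=\lceil\log n\rceil$. The *class* of step $t$ is the largest $j\le J$ such that $2^j$ divides $t$. A step $t$ of class $j$ has three parts.

1. Apply update $t$.
2. Perform the *check*: let $r=r(s2^j)$, and rebuild at $r$ if $D_r>2^j$. In that case the check *fires*.
3. Rebuild at $r(s)$.

An update changes each $u_l$ by at most 1 and increases each $D_l$ by at most 1. A rebuild at $r$ decreases $D_l$ by $D_r$ for every $l\le r$.

An *execution* consists of steps $1,\dots,t$ with some checks omitted. It is *timely* if every omitted check, of class $j$ at step $\tau$, satisfies $t<\tau+2^j$. Prefixes of timely executions are timely.

**Lemma 4.** Between any two operations of a timely execution, for every level $l$ and integer $j\ge0$,
$$u_l\le(s-3)2^j\quad\Longrightarrow\quad D_l\le4\cdot2^j .$$

*Proof.* Since $u_l\le2^J$ always, we may assume $j\le J$. Class $j$ occurs in every $2^{j+1}$ consecutive steps. So at most $3\cdot2^j$ updates ago, we either performed a class-$j$ check or were in the empty initial state.

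If level $l$ has been reset since then, $D_l\le3\cdot2^j$. Otherwise $u_l\le s2^j$ held at that time, just after the check, and so $D_l\le2^j$ held too. At most $3\cdot 2^j$ dirt has been added since. ∎

**Approximation.** Consider the end of a step of a timely execution. If $u_l\le s$, then $D_l=0$ by part 3. Otherwise apply Lemma 4 with the least valid $j$, which is at least 1. This gives $D_l\le8u_l/(s-3)\le10\varepsilon u_l$. By (1), $W\le40\varepsilon Y$. Lemma 2 now gives ratio $(1+O(\varepsilon))f$.

**Cost of a step.** A firing class-$j$ check has $u_r\le s2^j\le(s-3)2^{j+1}$, so $D_r\le8\cdot2^j$. It therefore takes $O(fs2^j)$ time. In the same way, the rest of a step takes $O(fs)$ time.

**The amortized variant.** Omit nothing. A firing class-$j$ check destroys more than $2^j$ dirt, and each update creates at most one unit. So the amortized time is $O(fs)$, and rebuilds handle at most $2s$ elements per update on average. Each purchase covers an inserted or rebuilt element, and each removal undoes a purchase. This bounds the recourse.

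For the worst case we need one more fact.

**Lemma 5.** Let $i\ge1$. Take at most $2^i$ consecutive steps of a timely execution, all of class less than $i$. The classes $k$ of the checks firing in these steps satisfy $\sum2^k\le5\cdot2^i$.

*Proof.* At the start of these steps let $r^*=r((s-3)2^i)$. As long as no rebuild occurs below $r^*$, every level $l<r^*$ in the range has $u_l>(s-4)2^i\ge s2^{i-1}$. By induction, all rebuilds in these steps are at levels $\ge r^*$.

By Lemma 4, $D_{r^*}$ starts at no more than $4\cdot2^i$. It gains at most $2^i$, and it loses more than $2^k$ at each firing check of class $k$. ∎

### 4.2 Background jobs

A *foreground* copy of the structure executes each step and answers queries. When a check of class $j>6$ would fire, the foreground omits it and pushes a *job* on a stack.

The job starts from the foreground's state at that moment. It performs the omitted check, finishes the step, and then executes all later steps in full. It reads them from a circular log of the last $2^J$ updates. When it completes the most recent step, it *commits*: its state becomes the foreground.

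After every foreground step we perform $\sigma$ units of background work, where $\sigma$ is a large constant times $fs$. Each unit goes to the job then on top of the stack.

**Memory.** States are never copied. A *layer* is a partial map from addresses to words, stored as an array with a list of its occupied cells. There is a visible base layer. Each job adds one visible layer and one private layer, both initially empty.

- The foreground writes to the topmost visible layer. It reads from the topmost visible layer that holds the address.
- An uncommitted job writes to its private layer. It reads from that layer first, and then from the visible layers of the jobs below it and the base. Those layers do not change before it commits.
- To commit, a job swaps the roles of its two layers. It then erases the now hidden layer and moves the cells of its visible layer to the next visible layer below, one cell at a time. It is popped when both layers are empty.

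A unit of work is one simulated instruction, or the erasure or move of one cell.

For each address we keep a bit mask of the layers holding it. By Lemma 6 below, classes strictly decrease up the stack, so there are $O(\log n)$ layers. Each read is then one masking operation and one highest-bit computation. Hence a unit of work takes $O(1)$ time, and an update takes $O(fs)$ time.

By induction, the foreground is the execution that omits exactly the checks of the uncommitted jobs. Each uncommitted job simulates the execution that omits exactly the checks of the uncommitted jobs below it. The next lemma shows that these executions are timely, which completes the proof of Theorem 1.

**Lemma 6.** A class-$j$ job pushed in step $\tau$ is popped by the end of step $\tau+2^{j-6}-1$.

*Proof.* Consider the earliest missed deadline. Until then all executions are timely. Let $T=2^{j-6}$.

Since $2^j$ divides $\tau$, the steps $\tau+1,\dots,\tau+T-1$ have class less than $j-6$. Jobs pushed in those steps have strictly earlier deadlines, which they meet. Call those pushed directly on top of our job its *children*.

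The checks of the children pushed before our job commits all fire in one common timely execution, because each child commits before the next is pushed. The same holds for the children pushed after our job commits. By Lemma 5, the classes $k$ of all children satisfy $\sum2^k\le10T$. A child of class $k$ is on the stack during at most $2^{k-6}$ steps. So jobs above ours use at most $10\sigma T/64$ units.

Our job simulates its own check, at most $T$ steps, and the checks firing in those steps. By Lemma 5 this takes $O(fs2^j)=O(fsT)$ units.

Its cleanup needs one unit for each cell that enters one of its layers. Such cells come from its own simulation, from the foreground at $O(fs)$ per step, and from its children. The children contribute at most $10\sigma T/64$ cells.

So our job and the jobs above it can use at most $O(fsT)+20\sigma T/64$ units in total, where the hidden constant does not depend on $\sigma$. For large enough $\sigma=\Theta(fs)$ this is less than $\sigma T$. But if the job was not popped, all $\sigma T$ units went to these jobs, a contradiction. ∎

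## 5. Proof of Theorem 2

Write $H=H_\Delta$. If $f\le H$, use the amortized variant of Theorem 1. So assume $f>H$, which gives $\log\Delta=O(f)$.

### 5.1 Reducing the cost range

Let $q=\lceil\log(\Delta/\varepsilon)\rceil$, and let $\mu(e)$ be the least cost of a set containing $e$. Remove $e$ from all sets of cost above $2^q\mu(e)$. The elements removed from a set $S$ can be covered by their cheapest sets at total cost at most $\varepsilon c_S$. So the optimum grows by a factor of at most $1+\varepsilon$.

Cut the integers into intervals of length $q/\varepsilon$, with a uniformly random shift. Send $e$ to a separate instance for the interval containing $\lfloor\log\mu(e)\rfloor$, and output the union of the covers.

For the elements of one set, $\lfloor\log\mu(e)\rfloor$ ranges over $q+1$ consecutive integers. So the set appears in at most two instances, and in two with probability at most $\varepsilon$. The optima of the instances therefore sum to at most $(1+\varepsilon)^2\mathrm{OPT}$ in expectation.

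From now on we fix the shift and consider one instance. Its costs differ by a factor of $2^{O(q/\varepsilon)}$.

### 5.2 The algorithm

Let $K=\lceil\log\Delta\rceil$. Let $\eta$ be the least power of two that is at least $\lambda/\varepsilon$. Let $\varphi$ be the largest power of two that is at most $1/(f(K+1))$. For each set $S$ define

$$h(S)=\lfloor\log(c_S/\eta)\rfloor,\qquad I(S)=\{h(S)-K,\dots,h(S)\},\qquad b_l(S)=2^{h(S)-l}.$$

For $l\in I(S)$, divide the sequence of all insertions into $S$ into consecutive *$l$-blocks* of $b_l(S)$ insertions each.

Each pair $(S,l)$ has a *mass* $x_l(S)$. It is initially zero, and it stays zero if $l\notin I(S)$. Define

$$z_l(S)=\varphi+\sum_{j\le l}4^{j-l}x_j(S),\qquad\text{so that}\qquad z_{l+1}(S)\ge z_l(S)/4 .$$

A *threshold* is a random variable $\theta$ equal to $2^{-k}$ with probability $2^{-k-1}$, for $k\ge0$. The function $\pi(x)=\Pr[\theta\le x]$ satisfies

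$$x/5\le\pi(x)\le x\qquad(0\le x\le5).\tag{3}$$

Each pair $(S,l)$ has its own independent threshold $\theta_{S,l}$, drawn on first use and never changed. The set $S$ is *open at $l$* if $\theta_{S,l}\le x_l(S)$.

**Insert $e$.** Let $S_e$ be a cheapest set containing $e$.

1. *Stop.* If some $S\ni e$ is open at a level $\le h(S_e)$, let $a(e)$ be the least such level. Buy a set containing $e$ that is open there, at level $a(e)$. This is a *gate purchase*. Otherwise let $a(e)=h(S_e)$ and buy $S_e$ at level $a(e)+1$. This is a *fallback purchase*.

   In both cases assign $e$ to the purchased set, let $\ell(e)$ be the purchase level, and set $y_e=2^{\ell(e)}$. Add $\eta$ to $d_{a(e)+1}$.

2. *Vote.* Draw a new independent threshold $\theta'_S$ for each $S\ni e$. The element *skips* a level $l\le a(e)$ if $\theta'_S\le x_l(S)$ for some $S\ni e$. It *votes* at all other levels $l\le a(e)$. Add 1 to $d_l$ for each skipped level.

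3. *Learn.* For each $S\ni e$ and each $l$-block of $S$ that ends with $e$, let $v$ be the number of insertions in the block that voted at $l$. If $v>0$, let $\xi$ be $v\,z_l(S)/b_l(S)$ rounded down to a power of two. Add $\xi$ to $x_l(S)$, and add $2\eta\,b_l(S)\,\xi$ to $d_l$. All values of $z$ are taken from before this step.

**Delete $e$.** Remove $e$. If it has taken part in a rebuild, add 1 to $d_{\ell(e)}$.

**After each update**, if some level has $d_r>\varepsilon u_r$, rebuild at the least such $r$.

**Rebuild at $r$.** Set $x_l(S)=0$ for all $S$ and all $l\ge r$. Votes in unfinished blocks are kept.

Shuffle $U_r$ uniformly and run the following greedy procedure, whose choices depend only on the shuffled list. Choose a set $S$ whose ratio $p$ of cost to number of uncovered elements of $U_r$ is within a factor $1+\varepsilon$ of the minimum. Buy it at level $\max(r,\lceil\log p\rceil)$. Assign its uncovered elements to it, with that level and with price $\max(p,2^{r-1})$. Repeat until $U_r$ is covered.

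At the end of each update, $d_l\le\varepsilon u_l$ for all $l$. By (1),

$$W\le4\varepsilon Y.\tag{4}$$

We will use the following *block property*. For $j\le l$, every end of a $j$-block is also the end of an $l$-block. So between an insertion and the learning step that ends its $l$-block, neither $x_l(S)$ nor $z_l(S)$ increases.

**Lemma 7.** At all times $x_l(S)<5$ and $\varphi\le z_l(S)<8$.

*Proof.* The mass $x_l(S)$ increases only at the end of a block containing a vote at $l$. At that vote $x_l(S)<\theta'_S\le1$, and by the block property $x_l(S)<1$ still holds. By induction the increase is at most $z_l(S)<1+1+5/3<4$. Finally, $z_l(S)\le1+5\cdot\frac43<8$. ∎

### 5.3 Each update creates little dirt

For the analysis, regard each shuffle as an independent uniform permutation applied to $U_r$ sorted by insertion time. This does not change the distribution of the algorithm.

**Lemma 8.** Fix a level $l$ and a moment in the update sequence. The thresholds $(\theta_{S,l})_S$ are independent of the masses $(x_l(S))_S$. At the insertion of $e$, they are independent of these masses and the event $a(e)\ge l$ jointly.

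*Proof.* Fix the permutations, all thresholds $\theta'$, and all $\theta_{S,j}$ with $j<l$. We claim that this determines the following data at all times:

- the dirt, masses and votes at levels $\le l$;
- the value $\min(\ell(e),l)$ for each live element;
- the set of elements of level $\le l$ that have taken part in a rebuild.

At an insertion, $\min(a(e),l)$ and $\min(\ell(e),l)$ depend only on which sets are open below $l$. The dirt of step 1 lands at a level $\le l$ only if $a(e)<l$. Steps 2 and 3 at levels $\le l$ use only $\min(a(e),l)$, the thresholds $\theta'$, and the listed data. The effect of a deletion on the listed data is also determined.

The listed data decide whether a rebuild at some $r\le l$ occurs. If it does, they determine $r$ and $U_r$, and hence its outcome. A rebuild at $r>l$ changes none of the listed data.

The claim follows by induction, and it implies the lemma. ∎

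**Lemma 9.** The expected total dirt created in $T$ updates is at most $18\eta T$.

*Proof.* A deletion creates at most one unit. A learning step creates at most $2\eta v\,z_l(S)$ dirt for a block. By the block property, we can pay for it by charging each voter $2\eta z_l(S)$, evaluated when the voter arrived.

Fix an insertion $e$, and evaluate everything at its arrival. Put

$$X_l=\sum_{S\ni e}x_l(S),\qquad p_l=1-\prod_{S\ni e}\big(1-\pi(x_l(S))\big),\qquad A_l=\mathbf 1[a(e)\ge l].$$

By Lemma 8, the element makes a gate purchase at level $l$ with probability $\mathbb E[A_lp_l]$. It makes at most one purchase, so

$$\sum_l\mathbb E[A_lp_l]\le1.\tag{5}$$

The thresholds $\theta'$ are new, so $e$ also skips level $l$ with probability $\mathbb E[A_lp_l]$. Thus it skips at most one level in expectation.

By (3) and Lemma 7, $1-p_l\le \exp(-X_l/5)$. Since $t\ln(1/t)\le1-t$ on $[0,1]$, we get $(1-p_l)X_l\le5p_l$.

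Both $\mathbb E[\mathbf 1[e\text{ votes at }l]\,X_l]$ and $\mathbb E[\mathbf 1[a(e)>l]\,X_l]$ are at most $\mathbb E[A_l(1-p_l)X_l]$. The first bound uses the thresholds $\theta'$, and the second uses Lemma 8. By (5),

$$\mathbb E\sum_{l:\ e\text{ votes at }l}X_l\le5,\qquad \mathbb E\sum_{l<a(e)}X_l\le5 .$$

By the definition of $z$,

$$\sum_{l:\ e\text{ votes at }l}\ \ \sum_{S\ni e:\ l\in I(S)}z_l(S)\ \le\ f(K+1)\varphi+\sum_{l:\ e\text{ votes at }l}X_l+\frac13\sum_{j<a(e)}X_j .$$

The right side has expectation at most $1+5+5/3$. So the expected dirt charged to $e$ in steps 1–3 is at most $\eta+1+\frac{46}{3}\eta\le18\eta$. ∎

### 5.4 The approximation ratio

Fix the end of an update. For a live element $e$, let $\rho(e)$ be the least level at which any rebuild has occurred since $e$ was inserted, or $\infty$ if there has been none. Put

$$\beta(e)=\min\{\rho(e),\,a(e)+1\}.$$

The learning rule controls the part of $y_e$ up to $2^{\beta(e)}$, and greedy controls the rest. The next two lemmas hold for every outcome of the random choices.

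**Lemma 10.** $\sum_e2^{\beta(e)}\le2W+O(\varepsilon H)\,\mathrm{OPT}$.

*Proof.* If $\rho(e)>a(e)+1$, the dirt that $e$ placed at level $\beta(e)=a(e)+1$ is still present.

Otherwise let $l=\rho(e)-1\le a(e)$. Level $l$ has not been reset since $e$ arrived. If $e$ skipped $l$, that unit of dirt is still present.

Elements of these two kinds contribute at most $2W$. Every remaining element has $\beta(e)=\rho(e)$ and voted at level $\rho(e)-1$.

Fix a set $S$ and drop it from the notation. Let $N_l$ be the number of remaining elements of $S$ with $\rho(e)=l+1$. Let $\tau_l$ be the last update in which level $l$ was reset, or 0 if there is none. Then $\tau_l\le\tau_{l+1}$, and the elements counted by $N_l$ arrived during the updates in $(\tau_l,\tau_{l+1}]$.

Let $l\in I$. No level $\le l$ is reset during those updates, so $z_l$ does not decrease. The $l$-blocks ending in those updates contain at least $N_l-b_l$ votes at $l$. A block with $v$ votes multiplies $z_l$ by at least $1+v/(2b_l)\ge2^{v/(2b_l)}$.

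Let $\zeta_l$ be the value of $z_l$ at the end of update $\tau_l$. Since $z_{l+1}\ge z_l/4$ at the end of update $\tau_{l+1}$,

$$\log\zeta_{l+1}\ \ge\ \log\zeta_l+\tfrac12\left(N_l/b_l-1\right)-2 .$$

Sum over $l\in I$ and apply Lemma 7:

$$\sum_{l\in I}N_l/b_l\le5(K+1)+2\log(8/\varphi)=O(\log(2f\Delta)).$$

No remaining element of $S$ has $l>h$, because $a(e)\le h$. Those with $l<h-K$ contribute at most $\Delta2^{h-K}\le2^h$. So the remaining elements of $S$ contribute at most

$$2^h+2^{h+1}\sum_{l\in I}N_l/b_l=O\!\left(\frac{c_S\log(2f\Delta)}{\eta}\right)=O(\varepsilon H)\,c_S .$$

Sum over the sets of an optimal cover. ∎

**Lemma 11.** $\sum_e\max\{0,\,y_e-2^{\beta(e)}\}\le(1+\varepsilon)H\cdot\mathrm{OPT}$.

*Proof.* Fix a set $S$ and a real $t>0$, and let $l=\lceil\log t\rceil$. Suppose $e\in S$ satisfies $2^{\beta(e)}<t<y_e$.

An element that has never taken part in a rebuild has $\beta(e)\ge\ell(e)$, and so $y_e\le 2^{\beta(e)}$. Hence $e$ has taken part in one. It follows that $\rho(e)=\beta(e)<l\le\ell(e)$.

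Consider the last reset of level $l$, which is a rebuild at some $r\le l$. It occurred after $e$ arrived. Later rebuilds only move elements among levels above $l$. So $e$ had level $\ge l$ just after this rebuild, and therefore took part in it. Let $p$ be the ratio at which it was covered.

- If $e$ received level $l$, its price has not changed since. Then $\max(p,2^{r-1})=y_e>t>2^{r-1}$, so $p>t$.
- If $e$ received a higher level, then $p>2^l\ge t$.

Thus all such elements of $S$, say $k$ of them, were covered at ratios above $t$ in the same greedy run. When the first of them was covered, $S$ offered a ratio of at most $c_S/k$. So $k\le(1+\varepsilon)c_S/t$. Integrating over $t$,

$$\sum_{e\in S}\max\{0,\,y_e-2^{\beta(e)}\}\le\int_0^\infty\min\left\{\Delta,\left\lfloor\frac{(1+\varepsilon)c_S}{t}\right\rfloor\right\}dt=(1+\varepsilon)Hc_S .$$

Sum over the sets of an optimal cover. ∎

Lemmas 10 and 11 together with (4) give $Y\le(1+O(\varepsilon))H\cdot\mathrm{OPT}+8\varepsilon Y$. Therefore

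$$Y\le(1+O(\varepsilon))H\cdot\mathrm{OPT},\qquad W=O(\varepsilon H)\,\mathrm{OPT}.$$

Every set in the cover comes from a purchase whose level has not been reset since. We bound the three kinds of such purchases.

- **Greedy.** The purchase costs $p$ for each element it covered. Each of these elements still has price at least $p$, or was deleted and left dirt contributing at least $p$ to $W$.
- **Fallback.** The purchase costs less than $\eta2^{h(S_e)+1}$. This is the contribution to $W$ of the dirt from step 1.
- **Gate.** A set bought at level $l$ is still open at $l$. Since $c_S<2\eta\,b_l(S)2^l$, the learning rule ensures $\sum_Sc_Sx_l(S)\le2^ld_l$. By Lemma 8 and (3), the expected cost of these purchases is at most $\sum_{l,S}c_S\,\mathbb E[x_l(S)]\le\mathbb E[W]$.

The first two kinds cost at most $Y+W$ together. So the expected cost of the cover is at most $\mathbb E[Y+2W]\le(1+O(\varepsilon))H\cdot\mathrm{OPT}$.

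### 5.5 Running time

**Steps 1 and 2.** Nonzero masses are multiples of $\varphi2^{-K}$, so all stored numbers fit in $O(1)$ words. Each set stores a $(K+1)$-bit mask of the levels at which it is open. For each $k$, it also stores a mask $M_k$ of the levels $l$ with $x_l>0$ and $\max(0,\lceil\log(1/x_l)\rceil)=k$.

For an element $e$, only the levels $h(S_e)-K,\dots,h(S_e)$ can stop it or be skipped. So the masks can be shifted into a common window of $O(1)$ words.

Step 1 takes the union of at most $f$ masks. In step 2, a set with $\theta'_S=2^{-k}$ contributes $M_0\cup\dots\cup M_k$, which takes $O(1)$ expected time.

**Step 3.** We count votes with a binary-counter scheme, in the spirit of [SU23]. Each set has counters $P[l]$ and $Q[l]$ for $l\in I(S)$. An insertion increments $P[a(e)]$, and it increments $Q[l]$ for each skipped level $l$. Indices outside $I(S)$ are ignored. By (5), this takes $O(f)$ expected time.

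The blocks ending at an insertion belong to levels $h(S),h(S)-1,\dots$, down to some level. Process them in this order. At level $l$ we have $v=P[l]-Q[l]$. We then add $P[l]$ to $P[l-1]$ and clear $P[l]$ and $Q[l]$.

When $x_l(S)$ changes, we update the masks and the stored values $z_l(S),\dots,z_{h(S)}(S)$ in $O(h(S)-l+1)$ time. This mass increases at most once per $2^{h(S)-l}$ insertions into $S$. Using per-level lists of nonzero masses, it is zeroed at most once per increase. Since $\sum_i(i+1)2^{-i}=O(1)$, the amortized cost is $O(1)$ per insertion into $S$.

**Rebuilds.** The instance has $L=O(q/\varepsilon+\log\eta)=O(f\eta/\varepsilon)$ levels. So after each update we can afford to test $d_l>\varepsilon u_l$ at every level.

Greedy uses the bucket queue of Section 2, since its ratios only increase. A rebuild at $r$ takes $O(fu_r+L+1/\varepsilon)$ time, apart from work charged to earlier purchases and mass increases. It destroys more than $\varepsilon u_r$ dirt.

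By Lemma 9, the sizes $u_r$ of the rebuilds in $T$ updates therefore sum to at most $18\eta T/\varepsilon$ in expectation. This bounds the reassignments and, as in Section 4.1, the recourse. The expected total time is $O(Tf\eta/\varepsilon)=O(T\lambda f/\varepsilon^2)$. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

The argument is in the spirit of lower bounds for the logarithmic method [BS80].

Let $\alpha=\lfloor c\log n\rfloor$, and take $\alpha n+1$ sets of unit cost. A set is *born* at the first update after which it is in the cover. Element $e_t$ belongs to all sets not born before update $t$. By induction, some set is still unborn after each update. That set contains all elements, so $\mathrm{OPT}=1$ and every cover has at most $\alpha$ sets.

Fix an integer $M>2$ with $2c/(M-2)\le1/(4\log M)$. Consider the pairs $(t,j)$ with $t\le n/2$ and $0\le j<\lfloor\log_M(n/2)\rfloor$. There are $(1-o(1))\,n\log n/(2\log M)$ of them.

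Call $(t,j)$ *quiet* if $e_t$ is assigned to the same set $S$ after each of the updates $t+M^j,\dots,t+M^{j+1}$. Distinct pairs that are not quiet give distinct reassignments.

For a quiet pair, $S$ was born in $[t,t+M^j]$. So at every time $T\in[t+2M^j,\,t+M^{j+1})$, the age of $S$ lies in $[M^j,M^{j+1})$. Let the pair pay $M^{-j}$ to $(T,S)$ for each such $T$. It pays $M-2$ in total.

A given $(T,S)$ determines $j$ through the age of $S$. It is paid by at most $M^j+1$ values of $t$, so it receives at most 2. There are at most $\alpha n$ pairs $(T,S)$ with $S$ in the cover at time $T$.

Hence at most $2\alpha n/(M-2)\le n\log n/(4\log M)$ pairs are quiet. The other $\Omega(n\log n)$ pairs give reassignments. ∎
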